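\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,left=3.2cm,right=3.2cm,top=3.6cm,bottom=3.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\val}{\operatorname{val}}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Theorem-intro}{Theorem}
\newtheorem{Corollary-intro}[Theorem-intro]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Definition-intro}{Definition}

\title{Cocompact envelopes of solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

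\begin{abstract}
We prove that a group sharing a cocompact envelope with a solvable group is elementary amenable. This was known for solvable groups of finite rank. More generally, if a solvable group acts geometrically on a proper metric space, then every group acting properly by isometries on that space is elementary amenable.

The result follows from a structure theorem: modulo its identity component, a cocompact envelope of a solvable group of nilpotent length $d$ has a normal series of length $d$ whose factors are directed unions of groups of polynomial growth. We also show that a nilpotent normal subgroup of a linear cocompact lattice in a totally disconnected group always lies in a normal subgroup of this last kind. The main tool is a quadrilateral made of four coupled random walks.
\end{abstract}

\maketitle

\section*{Introduction}

A \emph{cocompact envelope} of a group $\Gamma$ is a locally compact group in which $\Gamma$ embeds as a discrete cocompact subgroup. Basic examples are the automorphism groups of the Cayley graphs of $\Gamma$, and more generally the isometry groups of proper metric spaces on which $\Gamma$ acts faithfully and geometrically. Given $\Gamma$, one would like to describe its cocompact envelopes, and the other groups $\Lambda$ that share one with it. For finitely generated groups, sharing a cocompact envelope implies being quasi-isometric.

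Bader--Furman--Sauer \cite{BFS} obtained a structure theorem for the envelopes of a large class of groups having no infinite amenable commensurated subgroup. This paper deals with solvable groups, which lie at the other extreme.

\subsection*{Solvable groups of arbitrary rank}

Erschler \cite{Erschler} observed that a solvable group may have the same Cayley graph as a group that is not virtually solvable. Le Boudec \cite{LB} showed that even a solvable group of finite rank can share a cocompact envelope with such a group. So the question is what part of solvability does survive.

For a finitely generated solvable group $\Gamma$ of finite rank, an answer is given in \cite[Theorem 4.2, Corollary 4.10]{LB}. In every cocompact envelope of $\Gamma$, the identity component and the locally elliptic radical generate an open subgroup, and any other cocompact lattice is elementary amenable. The proof uses Shalom's property $H_{FD}$ \cite{Shalom}, which Cornulier--Tessera \cite{CT} established for these groups. That property fails for a group as simple as $\Z\wr\Z$ \cite{Shalom}. Our first result needs no assumption on the rank, nor finite generation.

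\begin{Theorem-intro}\label{thm-EA}
Let $\Gamma$ be a solvable group and $G$ a cocompact envelope of $\Gamma$. Then every discrete subgroup of $G$ is elementary amenable. In particular, a group sharing a cocompact envelope with a solvable group is elementary amenable.
\end{Theorem-intro}

Theorem \ref{thm-depth} also bounds the number of extensions needed. In geometric terms, if some solvable group acts geometrically on a proper metric space $X$, then every group acting properly by isometries on $X$ is elementary amenable. By \cite{Chou}, a finitely generated infinite group that is simple, or torsion, or of intermediate growth has no such action.

For polycyclic groups much more is known: they are rigid under commability \cite[Theorem 7]{LB}, and a proof of their quasi-isometric rigidity has recently been announced \cite{OAI}. We do not use these results. We do not know whether a group that is only quasi-isometric, or commable, to an arbitrary solvable group must be elementary amenable.

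\subsection*{The structure of the envelopes}

Theorem \ref{thm-EA} comes from a description of the envelope itself.

\begin{Definition-intro}
A totally disconnected locally compact group $G$ is \emph{regionally polynomial} if all its compactly generated open subgroups have polynomial growth. A \emph{polynomial series} of length $d$ is a chain $1=R_0\leq R_1\leq\dots\leq R_d=G$ of closed normal subgroups such that each $R_i/R_{i-1}$ is regionally polynomial.
\end{Definition-intro}

Locally elliptic groups are regionally polynomial, and a discrete group is regionally polynomial exactly when it is locally virtually nilpotent. Recall that the \emph{nilpotent length} of a solvable group is the least length of a normal series with nilpotent factors. It is at most the derived length.

\begin{Theorem-intro}\label{thm-series}
Let $G$ be an amenable totally disconnected locally compact group with a closed cocompact solvable subgroup of nilpotent length at most $d$, where $d\geq 1$. Then $G$ has a polynomial series of length $d$.
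\end{Theorem-intro}

This applies to $G/G^0$ whenever $G$ is a cocompact envelope of a solvable group. When second countable, $G/G^0$ is therefore elementary in the sense of Wesolek \cite{Wesolek}. The group $\mathrm{SL}_2(\mathbb{Q}_p)$ shows that amenability is needed. Solvable linear groups are virtually nilpotent-by-abelian by Mal'cev's theorem, and for them we obtain:

\begin{Corollary-intro}\label{cor-linear}
Let $\Gamma$ be a finitely generated group that is virtually nilpotent-by-abelian, for instance metabelian, or solvable and linear over a field. If $\Lambda$ shares a cocompact envelope with $\Gamma$, then $\Lambda$ is (locally virtually polycyclic)-by-(virtually abelian). If the envelope is totally disconnected, then $\Lambda$ is (locally virtually nilpotent)-by-(virtually abelian).
\end{Corollary-intro}

\subsection*{Nilpotent normal subgroups}

By \cite[Theorem 2.8]{LB}, a \emph{finitely generated} nilpotent normal subgroup of a cocompact lattice in a totally disconnected group normalizes a compact open subgroup. The lamplighter group shows that this is false without finite generation \cite[Remark 2.9]{LB}. The following substitute is in the spirit of the theorems of Bieberbach, Mostow and Auslander on lattices in Lie groups \cite{Raghunathan}. Here the ambient group need not be amenable.

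\begin{Theorem-intro}\label{thm-nilp}
Let $\Gamma$ be a cocompact lattice in a totally disconnected locally compact group $G$. Suppose that all finitely generated amenable subgroups of $\Gamma$ are virtually solvable, as is the case if $\Gamma$ is solvable or linear. Then every nilpotent normal subgroup of $\Gamma$ is contained in a regionally polynomial closed normal subgroup of $G$.
\end{Theorem-intro}

\subsection*{Convention}
From now on \emph{tdlc} stands for totally disconnected locally compact. A \emph{character} is a continuous homomorphism to $\R$.

\subsection*{Outline and organisation}

Let $G$ be a tdlc envelope of a solvable group $\Gamma$, and let $A$ be an abelian normal subgroup of $\Gamma$. The main point is to show that a subgroup $O$, generated by a compact open subgroup and finitely many conjugates of elements of $A$, has polynomial growth.

Suppose it does not. In Section \ref{sec-branching} we find a character of a finite index subgroup of $\Gamma\cap O$ that is \emph{branching}: like the height function of $\mathrm{Sol}$ or of a lamplighter group, it forces efficient paths between certain high points to descend a long way. This character gives a harmonic function $h$ on a Cayley--Abels graph of $O$.

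Section \ref{sec-heights} is the core of the paper. With probability bounded below, a random walk path descends no further than its endpoints force it to. Commutativity of $A$ allows us to close up four random walk paths into a quadrilateral. When all four sides have the above property, the minimum of $h$ is nearly attained on two of them. On the other hand, if $A$ does not preserve $h$, a Brownian scaling limit shows that the four minima are far apart. So $h$ is preserved by the generators of $O$ and their conjugates, which is absurd. The theorems above are deduced in Section \ref{sec-solvable}.

Using quadrilaterals to detect height is an idea of Eskin--Fisher--Whyte \cite{EFW}, whose quadrilaterals have nearly vertical sides. Viewing a character of one lattice as a random cocycle for another goes back to Shalom \cite{Shalom}.

\section{Preliminaries}

\subsection{On cocompact subgroups}

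A subgroup $\Gamma$ of a locally compact group $G$ is \emph{cobounded} if $G=K\Gamma$ with $K$ compact, and \emph{cocompact} if it is also closed. Coboundedness is preserved by passing to quotients of $G$ and by intersecting with open subgroups. A cocompact subgroup is compactly generated if and only if $G$ is. We refer to \cite{CH} for these facts.

\begin{Lemma}\label{lem-modular}
Let $L$ be a cocompact subgroup of an amenable locally compact group $G$. Then $G/L$ has a $G$-invariant probability measure, and the modular function of $G$ restricts to that of $L$. It is trivial on every closed nilpotent normal subgroup of $L$.
\end{Lemma}

\begin{proof}
The measure exists by amenability, and its existence forces the equality of modular functions. The modular function of $L$ restricts to that of any closed normal subgroup, and nilpotent groups are unimodular.
\end{proof}

\subsection{On polynomial growth}

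A compactly generated tdlc group has polynomial growth if and only if it has a compact open normal subgroup with virtually nilpotent quotient \cite{Trofimov,Losert}. It then has a largest compact normal subgroup, which is open. Polynomial growth passes to closed subgroups and to quotients, and from a cocompact subgroup to the ambient group. It holds for compactly generated nilpotent groups \cite{Guivarch}.

It follows that nilpotent tdlc groups are regionally polynomial, and that being regionally polynomial passes to closed subgroups, and from a cocompact subgroup to the ambient group.

\subsection{On graphs and mass transport}\label{subsec-graphs}

Our graphs are connected and locally finite, carry a loop at each vertex, and are identified with their vertex sets. A \emph{Cayley--Abels graph} of a compactly generated tdlc group $G$ is such a graph structure on $G/U$ that is $G$-invariant, where $U$ is a compact open subgroup. If each vertex has $D$ neighbours (itself included), the \emph{random walk} is the Markov chain with kernel $P(y,y')=1/D$ for adjacent $y,y'$.

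Let a unimodular group $L$ act continuously and properly on a graph $Y$, with finitely many orbits represented by $o_1,\dots,o_s$. Let $(m_i)$ be the probability vector with $m_i$ inversely proportional to the Haar measure of the stabilizer of $o_i$. The mass transport principle \cite[\S 8.2]{LP} states that
\begin{equation}\label{eq-MTP}
\sum_i m_i\sum_{y\in Y}\Phi(o_i,y)=\sum_i m_i\sum_{y\in Y}\Phi(y,o_i)
\end{equation}
for every $L$-invariant $\Phi:Y\times Y\to[0,\infty]$. It then also holds for invariant real functions supported on edges.

\section{Branching characters}\label{sec-branching}

\subsection{Definition and first properties}

Let $f$ be a Lipschitz function on a graph $Y$. The \emph{weight} of a path $\gamma=(y_0,\dots,y_n)$ is
\[
\ell_f(\gamma)=\sum_{k=0}^n e^{-f(y_k)}.
\]
We write $d_f(y,y')$ for the infimum of the weights of paths from $y$ to $y'$. The function $d_f$ is symmetric and satisfies the triangle inequality.

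\begin{Definition}
The function $f$ is \emph{branching} if
\[
\sup_{y,y'\in Y} d_f(y,y')\,e^{\min(f(y),f(y'))}=\infty .
\]
\end{Definition}

\begin{Lemma}\label{lem-pullback}
Let $\varphi:Y\to Y'$ be a Lipschitz map whose image is within bounded distance of every vertex. Let $f,f'$ be Lipschitz functions on $Y,Y'$ with $f-f'\circ\varphi$ bounded. If $f'$ is branching, so is $f$.
\end{Lemma}

\begin{proof}
Given $y_1',y_2'\in Y'$, choose $y_i$ with $\varphi(y_i)$ at bounded distance from $y_i'$. Any path from $y_1$ to $y_2$ yields, by interpolation, a path from $y_1'$ to $y_2'$ whose weight is at most a constant times larger. Moreover $f(y_i)-f'(y_i')$ is bounded.
\end{proof}

A character of a compactly generated tdlc group vanishes on compact subgroups, so it defines a function on each Cayley--Abels graph. We call the character \emph{branching} if it is non-zero and this function is branching. By Lemma \ref{lem-pullback} this does not depend on the graph, and it is preserved by restriction to a cocompact subgroup and by pullback from a quotient.

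\begin{Lemma}\label{lem-nilp-kernel}
A branching character $\chi$ of a compactly generated tdlc group $L$ vanishes on every nilpotent normal subgroup $N$.
\end{Lemma}

\begin{proof}
Suppose $t\in N$ has $\chi(t)>0$, and let $c$ be the class of $N$. Fix a Cayley--Abels graph $L/U$ and a compact symmetric generating set $S$. For $s\in S$ put $u_0=s$ and $u_{j+1}=u_j^{-1}t^{-1}u_jt$. Then $t^{-1}u_jt=u_ju_{j+1}$ and $u_{c+1}=1$. Hence $t^{-k}st^k$ is the product of $s$ and a word of length at most $(k+1)^c$ in $u_1,\dots,u_c$, and these letters lie in $\ker\chi$. For $g\in L$ this gives
\[
d_\chi(gt^kU,gst^kU)\leq C(k+1)^ce^{-\chi(g)-k\chi(t)}.
\]
So $d_\chi(gt^kU,g't^kU)\to0$ as $k\to\infty$, for all $g,g'\in L$. Since $d_\chi(gU,gt^kU)\leq Ce^{-\chi(g)}$ for all $k\geq0$, we get $d_\chi(gU,g'U)\leq C(e^{-\chi(g)}+e^{-\chi(g')})$. Thus $\chi$ is not branching.
\end{proof}

\subsection{Compact generation of kernels}

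The first lemma adapts an argument of Bieri--Neumann--Strebel \cite{BNS}.

\begin{Lemma}\label{lem-BNS}
Let $H$ be a compactly generated tdlc group with no branching character, and $\pi:H\to\Z^m$ a continuous surjective homomorphism. Then $\ker\pi$ is compactly generated.
\end{Lemma}

\begin{proof}
View $\pi$ as a map on a Cayley--Abels graph $Y$. Choose $Y$ so that each vertex has, for each standard basis vector $e_j$, neighbours at which $\pi$ changes by $e_j$ and by $-e_j$. Let $B$ bound the Euclidean norm of the increments of $\pi$ along edges.

Fix a unit vector $u$ and put $\chi_u=\langle u,\pi\rangle$. As $\chi_u$ is not branching, there is $C$ such that any two vertices $z',z''$ are joined by a path on which $\chi_u\geq\min(\chi_u(z'),\chi_u(z''))-C$. Choose $v=\pm e_j$ and $k\geq 1$ with $k\langle u,v\rangle\geq B+C+2$.

Let $y',y''$ be neighbours of a vertex $y$. From each of them follow $k$ edges with increment $v$, and join the two endpoints by a middle path on which $\chi_u\geq\chi_u(y)+2$. We call the resulting path from $y'$ to $y''$ a \emph{detour}. There are finitely many triples $(y,y',y'')$ modulo $H$, so detours can be chosen of bounded length. Hence for all unit vectors $u'$ near $u$ we have $\langle u',v\rangle\geq\langle u,v\rangle/2$, and $\chi_{u'}\geq\chi_{u'}(y)+1$ on the middle paths. If $\pi(y)=-ru'$ with $r$ large, it follows that $\|\pi\|$ decreases strictly along the $v$-edges, and is less than $r$ on the middle path.

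By compactness of the unit sphere there is $r_0$ with the following property. If $\|\pi(y)\|=r>r_0$ and $y',y''$ are neighbours of $y$ with $\|\pi(y')\|,\|\pi(y'')\|\leq r$, then $y'$ and $y''$ are joined by a path with $\|\pi\|<r$ at all interior vertices. Take a path with endpoints in $\pi^{-1}(0)$, and repeatedly replace a vertex maximizing $\|\pi\|$ in this way. After finitely many steps the path lies in $\{\|\pi\|\leq r_0\}$. So $\pi^{-1}(0)$ lies in one connected component of that set. The group $\ker\pi$ acts properly on this component with finitely many orbits, and is therefore compactly generated.
\end{proof}

The second lemma will reduce nilpotent quotients to abelian ones.

\begin{Lemma}\label{lem-central}
Let $M_0\leq M$ be open normal subgroups of a tdlc group $H$. Suppose that $H/M_0$ is nilpotent, and that $M/M_0$ is infinite cyclic and central in $H/M_0$. If $M$ is compactly generated and $M_0$ is not, then some homomorphism $H/M_0\to\R$ is non-zero on $M/M_0$.
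\end{Lemma}

\begin{proof}
Write $M=M_0\rtimes\langle z\rangle$, and choose a compact identity neighbourhood $S\subset M_0$ with $M=\langle S,z\rangle$. The sets $S_j=z^jSz^{-j}$ generate $M_0$. Put $E_n=\langle S_j:j\leq n\rangle$.

If $E_0=M_0$, then by compactness $S_1\subset\langle S_{-k},\dots,S_0\rangle$ for some $k$, and by induction this subgroup contains $S_n$ for all $n\geq1$. If the same held with $z^{-1}$ in place of $z$, then $M_0$ would be compactly generated. So we may assume $E_0\neq M_0$. The $E_n$ are conjugate to $E_0$, so the function $\val(x)=\min\{n\geq0:x\in E_n\}$ is unbounded on $M_0$.

Let $g\in H$. We have $gzg^{-1}=x_0z$ with $x_0\in M_0$. Choose $c\geq0$ such that $E_c$ contains $x_0$ and $gSg^{-1}$. Then $(x_0z)^j\in E_{c+\max(j,0)}z^j$ for all $j\in\Z$, and hence $gE_ng^{-1}\leq E_{n+c}$ for $n\geq0$. Applying this also to $g^{-1}$, we see that $\val(gxg^{-1})-\val(x)$ is a bounded function of $x$. For $\val(x)$ large enough, it equals $0$ if $g\in M_0$, and $1$ if $g=z$.

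Choose $x_n\in M_0$ with $\val(x_n)\to\infty$, and let $\varphi(g)$ be the limit of $\val(gx_ng^{-1})-\val(x_n)$ along a non-principal ultrafilter. Then $\varphi$ is a function on $Q=H/M_0$, we have $\varphi(zq)=\varphi(q)+1$, and $q\mapsto\varphi(gq)-\varphi(q)$ is bounded for each $g\in Q$. Averaging this last function with a left-invariant mean on $Q$ gives a homomorphism $Q\to\R$ taking the value $1$ at $z$.
\end{proof}

\subsection{Existence of branching characters}

We use the following consequence of work of Groves \cite{Groves}; see \cite[Theorem 1.6, Lemma 2.2 and \S 5]{Breuillard}.

\begin{Theorem}\label{thm-Groves}
Let $\Gamma$ be a finitely generated solvable group that is not virtually nilpotent. Then a finite index subgroup of $\Gamma$ acts on a local field $\mathbf{k}$ by maps $x\mapsto\alpha(g)x+\beta(g)$, with non-abelian image and with $|\alpha|$ not identically $1$.
\end{Theorem}

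\begin{Proposition}\label{prop-existence}
Let $H$ be a compactly generated tdlc group with a polynomial series, for instance a solvable one. If $H$ does not have polynomial growth, then some finite index open subgroup of $H$ has a branching character.
\end{Proposition}

\begin{proof}
Choose $i$ such that $H/R_{i+1}$ has polynomial growth and $H/R_i$ does not. We may replace $H$ by $H/R_i$, and then by a finite index open subgroup. So we may assume that $H$ has a regionally polynomial open normal subgroup $N$ with $H/N$ torsion-free nilpotent.

Suppose first that $N$ is compactly generated. Its largest compact normal subgroup $K$ is open and normal in $H$, and $H/K$ is virtually polycyclic but not virtually nilpotent. After passing to a finite index subgroup, Theorem \ref{thm-Groves} gives an affine action of $H/K$ on $\mathbf{k}$. Put $\chi=-\log|\alpha|$. Since $|gs\cdot0-g\cdot0|=e^{-\chi(g)}|s\cdot0|$, we have $|g\cdot0-g'\cdot0|\leq Cd_\chi(g,g')$ on a Cayley graph of $H/K$. Choose $t$ with $\chi(t)>0$, and a commutator $b$ acting as a non-trivial translation. Then $d_\chi(t^n,bt^n)$ is bounded away from zero, while $\chi(t^n)=\chi(bt^n)\to\infty$. So $\chi$ is branching.

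Suppose now that $N$ is not compactly generated. Refine the series of isolators of the lower central series of $H/N$. This gives normal subgroups $N=N_0<\dots<N_s=H$ with $N_{j+1}/N_j$ infinite cyclic and central in $H/N_j$, such that some $N_r/N$ is the isolator of the derived subgroup of $H/N$. Let $j$ be the largest index for which $N_j$ is not compactly generated. Every homomorphism $H/N\to\R$ vanishes on $N_r/N$, so Lemma \ref{lem-central} gives $j\geq r$. Thus $H/N_j$ is free abelian, and Lemma \ref{lem-BNS} shows that $H$ has a branching character.
\end{proof}

\section{Harmonic heights and abelian subgroups}\label{sec-heights}

Throughout this section $G$ is a compactly generated, amenable, unimodular tdlc group. By Lemma \ref{lem-modular} its cocompact subgroups are unimodular.

\begin{Definition}
A \emph{harmonic height} on a Cayley--Abels graph $Y$ of $G$ is a function $h:Y\to\R$ such that:
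\begin{enumerate}
\item $h\circ g-h$ is constant for all $g$ in some cocompact subgroup $H$ of $G$;
\item $Ph=h$, and every vertex has a neighbour where $h$ takes a different value;
\item $h$ is branching.
\end{enumerate}
\end{Definition}

The aim of the section is the following result. No relation between $A$ and $H$ is assumed.

\begin{Theorem}\label{thm-invariance}
Let $h$ be a harmonic height on $Y$, and let $A$ be a closed abelian subgroup of $G$ with cocompact normalizer. Then $h(ay)=h(y)$ whenever $a\in A$ and $ay$ is adjacent to $y$.
\end{Theorem}

\subsection{Existence of harmonic heights}

\begin{Lemma}\label{lem-height}
Suppose that a cocompact subgroup $H$ of $G$ has a branching character $\chi$. Let $U$ be a compact open subgroup and $F$ a finite subset of $G$. Then there is a Cayley--Abels graph on $G/U$ that carries a harmonic height, and in which $U$ is adjacent to $aU$ for all $a\in F$.
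\end{Lemma}

\begin{proof}
Let $o_1,\dots,o_s$ represent the $H$-orbits in $G/U$, and pick $t\in H$ with $\chi(t)\neq0$. Choose a Cayley--Abels graph $Y$ containing the required edges and the edges $\{o_i,to_i\}$. Define $h_0(go_i)=\chi(g)$ for $g\in H$. The function $Ph_0-h_0$ is $H$-invariant, and by \eqref{eq-MTP} it has mean zero for the weights $(m_i)$. On $H$-invariant functions, $P$ is an irreducible finite Markov chain with stationary distribution $(m_i)$. So $Ph_0-h_0=u-Pu$ for some $H$-invariant function $u$. The function $h=h_0+u$ satisfies (1) and (2), and it is branching by Lemma \ref{lem-pullback}.
\end{proof}

\subsection{Random walk paths are efficient}

Call a path $\gamma$ from $y$ to $y'$ \emph{$\delta$-efficient} for $h$ if $d_h(y,y')\geq\delta\,\ell_h(\gamma)$. This is unaffected by adding a constant to $h$.

\begin{Proposition}\label{prop-efficient}
Let $h$ be a harmonic height. There are $\delta\in(0,1)$ and $n_0$ such that, for every $n\geq n_0$ and every starting vertex, the random walk path $(w_0,\dots,w_n)$ is $\delta$-efficient with probability at least $\delta$.
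\end{Proposition}

\begin{proof}
Positive constants $c,C,C_0,C_1,\dots$ depend only on $Y$ and $h$, and the first two may change from line to line. Normalize $h(w_0)=0$. Then $S_k=h(w_k)$ is a martingale. As $H$ has finitely many orbits, its increments are bounded by some $B\geq1$, and their conditional variances are at least $c$. So for $\theta\in\{1/2,1\}$, the conditional expectation of $e^{-\theta S_{k+1}}$ given the past is at least $(1+c)e^{-\theta S_k}$. Consequently, if $\zeta$ is a stopping time with $S_k\geq-m$ for all $k\leq\zeta$, then
\begin{equation}\label{eq-green}
\E\sum_{k<\zeta}e^{-\theta S_k}\leq Ce^{\theta m}.
\end{equation}

\smallskip
\emph{Step 1: escaping upwards.} We claim that for $n\geq1$,
\begin{equation}\label{eq-escape}
\Prob\Big(\sum_{k=0}^ne^{-S_k}\leq C_1\Big)\geq\frac{c}{\sqrt n}.
\end{equation}
Let $T=4B\sqrt n$, and let $\zeta$ be the exit time from $(-1,T)$, which is almost surely finite. Put $J=\sum_{k<\zeta}e^{-S_k}$ and $Z=\max(S_\zeta+1,0)$. Optional stopping gives $\E Z\geq1$. Together with \eqref{eq-green} for $\theta=1/2$, it also gives
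\[
\E[ZJ]\leq\E[(S_\zeta+1+B)J]=\E\sum_{k<\zeta}(S_k+1+B)e^{-S_k}\leq C_0.
\]
Hence $\E[Z;J\leq2C_0]\geq1/2$. Since $Z\leq T+B+1$, the event $\{S_\zeta\geq T,\ J\leq2C_0\}$ has probability at least $c/\sqrt n$. Given this event, Doob's inequality shows that the martingale stays above $T/2$ for $n$ further steps with probability at least $3/4$. As $(n+1)e^{-T/2}$ is bounded, \eqref{eq-escape} follows.

\smallskip
\emph{Step 2: descending.} For an integer $i\geq1$, let $\tau_i$ be the first time that $S_k\leq-i$. The exit time from $(-i,4(i+B))$ has expectation at most $Ci^2$, and the exit occurs at the top with probability at most $1/5$. So $\Prob(\tau_i\leq n/2)\geq 3/4$ when $i\leq c\sqrt n$. By \eqref{eq-green} and Markov's inequality, for these $i$ we get
\begin{equation}\label{eq-descent}
\Prob\Big(\tau_i\leq n/2\ \text{ and }\sum_{k\leq\tau_i}e^{-S_k}\leq C_2e^i\Big)\geq\frac12 .
\end{equation}

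\smallskip
\emph{Step 3: changing branch.} For every vertex $y$ there is a vertex $y^*$ with
\[
d_h(y,y^*)\geq(C_1+C_2+1)\max(e^{-h(y)},e^{-h(y^*)}).
\]
Indeed, branching provides pairs satisfying this inequality with an arbitrarily large constant, and we can translate by $H$ to bring the first point within bounded distance of $y$. As $H$ has finitely many orbits, we may fix for each $y$ a path from $y$ to $y^*$ of length at most $r$, with $r$ independent of $y$.

Let $n\geq2r$. Let $\mathcal E_i$ be the event that:
\begin{itemize}
\item the event in \eqref{eq-descent} occurs;
\item the walk then follows the fixed path from $y=w_{\tau_i}$ to $y^*$;
\item its next $n$ steps form a path of weight at most $C_1e^{-h(y^*)}$.
\end{itemize}
By the strong Markov property and \eqref{eq-escape}, $\Prob(\mathcal E_i)\geq c/\sqrt n$ for $1\leq i\leq c\sqrt n$. On $\mathcal E_i$ we have $e^i\leq e^{-h(y)}\leq e^{i+B}$, so the triangle inequality gives
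\[
e^i\leq d_h(y,y^*)-C_2e^{i}-C_1e^{-h(y^*)}\leq d_h(w_0,w_n)\leq\ell_h(w_0,\dots,w_n)\leq C_3e^i .
\]
Thus the path is $C_3^{-1}$-efficient on $\mathcal E_i$. These inequalities also show that at most $1+\log C_3$ of the events $\mathcal E_i$ can occur simultaneously. So for large $n$ the probability of their union is bounded below.
\end{proof}

\subsection{Minima of two Brownian motions}

The next lemma is close to a result of Tsirelson on last zeros \cite{Tsirelson}; see also \cite{Cator} for the case of constant correlation. We give a proof of the form we need.

\begin{Lemma}\label{lem-Brownian}
Let $X,X'$ be standard Brownian motions on $[0,1]$ with respect to the same filtration $(\mathcal F_t)$. Suppose $d\langle X,X'\rangle_t\leq\rho\,dt$ for a constant $\rho<1$. Then $\min X\neq\min X'$ almost surely.
\end{Lemma}

\begin{proof}
Almost surely the minima are attained at unique, irrational times $\tau,\tau'$. If the minima are equal and $\tau'<\tau$, then $\min_{[q,1]}X=\min_{[0,q]}X'$ for some rational $q<1$. This has probability zero, because the left-hand side has a non-atomic law given $\mathcal F_q$. The case $\tau<\tau'$ is symmetric. It remains to prove that $\Prob(\tau=\tau')=0$.

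We may assume $\rho>0$. Put $p=1/(1+\rho)\in(1/2,1)$. Let $R_t=X_t-\min_{[0,t]}X$, define $R'$ likewise, and put $W=(RR')^p$. While $W>0$ we have $dR=dX$ and $dR'=dX'$, so by It\^o's formula the drift of $W$ is at most
\[
W\Big(\frac{p(p-1)}2\Big(\frac1{R^2}+\frac1{R'^2}\Big)+\frac{p^2\rho}{RR'}\Big)\leq\frac{pW}{RR'}\,(p-1+p\rho)=0 .
\]
So $W$, started at any fixed time and stopped at its next zero, is a non-negative supermartingale.

Fix $N$, and for $1\leq k\leq N$ let $J_k=[(k-1)/N,k/N]$. Let $\mathcal A_k$ be the event that each of $R$ and $R'$ has a zero in $J_k$. Let $\mathcal B_k\subset\mathcal A_k$ be the event that, in addition, $W>0$ on $[k/N,1]$. If $\tau=\tau'$ then some $\mathcal B_k$ occurs. The arcsine law gives $\Prob(\mathcal A_k)\leq\frac2\pi\arcsin(k^{-1/2})\leq k^{-1/2}$.

On $\mathcal A_k$, the values $R_{k/N}$ and $R'_{k/N}$ are bounded by the oscillations of $X$ and $X'$ on $J_k$, which are $O(N^{-1/2})$ in every $L^q$ with $q<\infty$. For $\theta\in(0,1)$, H\"older's inequality therefore yields
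\[
\E[W_1;\mathcal B_k]\leq\E[W_{k/N};\mathcal A_k]\leq C_\theta N^{-p}k^{-\theta/2}.
\]
Summing over $k$, we get $\E[W_1;\tau=\tau']\leq C'_\theta N^{1-p-\theta/2}$. For $\theta$ close to $1$ this tends to zero as $N\to\infty$. Since $W_1>0$ almost surely, $\Prob(\tau=\tau')=0$.
\end{proof}

\subsection{The proof of Theorem \ref{thm-invariance}}

Let $L$ be the normalizer of $A$. Suppose for a contradiction that $h(a_0o)\neq h(o)$, where $a_0\in A$ and $a_0o$ is adjacent to $o$. Let $o_1=o,o_2,\dots,o_s$ and $(m_i)$ be as in \S\ref{subsec-graphs}, for the action of $L$.

\smallskip
\emph{Step 1: a random height.} Let $\Omega$ be the $G$-orbit of $h$ in the space of functions on $Y$ modulo constants, with the topology of pointwise convergence. It is a continuous equivariant image of $G/H$. So it is compact, and has a $G$-invariant probability measure, necessarily of full support. The integral
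\[
\int_\Omega(f(a_0o)-f(o))^2\,d\nu(f)
\]
is positive for that measure. Hence it is positive for some extreme point $\nu$ of the set of $L$-invariant probability measures. We fix such a $\nu$, which is $L$-ergodic. Proposition \ref{prop-efficient} holds for all $f\in\Omega$, with the same $\delta$ and $n_0$.

Let $f$ have law $\nu$, and let $(w_k)$ be an independent random walk that starts at $o_i$ with probability $m_i$. For every bounded measurable $L$-invariant function $\varphi$ on $\Omega\times Y$,
\begin{equation}\label{eq-ergodic}
\frac1n\sum_{k<n}\varphi(f,w_k)\longrightarrow\bar\varphi:=\sum_im_i\int\varphi(f,o_i)\,d\nu(f)\qquad\text{in }L^2 .
\end{equation}
To see this, equip the $L$-invariant functions with the inner product $\langle\varphi,\psi\rangle=\overline{\varphi\psi}$. By \eqref{eq-MTP}, $P$ is a self-adjoint contraction, and $\langle\varphi-P\varphi,\varphi\rangle$ is half the mean square increment of $\varphi$ along an edge. A vector fixed by $P$ is thus independent of $y$, and is constant by ergodicity. Since $\E[\varphi(f,w_j)\varphi(f,w_k)]=\langle\varphi,P^{|k-j|}\varphi\rangle$, the mean ergodic theorem gives \eqref{eq-ergodic}.

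\smallskip
\emph{Step 2: a quadrilateral of random walks.} For $y\in Lo$, let $\lambda_y$ be the law of $ga_0g^{-1}$, where $g$ is Haar distributed in the compact set $\{g\in L:go=y\}$. For other $y$ let $\lambda_y$ be the Dirac mass at $1$. This is an $L$-equivariant family of probability measures on $A$, and $ay$ is adjacent to $y$ for $\lambda_y$-almost every $a$. As $A$ is abelian, $\lambda_{by}=\lambda_y$ for all $b\in A$.

Let $Q(y,\cdot)$ be the law of $a^{\eta-\xi}y$, where $a$ has law $\lambda_y$ and $\xi,\eta\in\{0,1\}$ are independent fair bits. The kernel $Q$ is $L$-invariant, and it is symmetric because $\lambda$ is constant on $A$-orbits. With $\varepsilon=1/D$, the kernel $P_0=P-\varepsilon Q$ is non-negative, symmetric and $L$-invariant, with row sums $1-\varepsilon$.

Define a random \emph{skeleton} $(z_0,a_1,z_1,\dots,a_n,z_n)$ as follows. Let $z_0=o_i$ with probability $m_i$. At step $k$:
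\begin{itemize}
\item with probability $\varepsilon$ there is a \emph{switch}: $z_k=z_{k-1}$, and $a_k$ has law $\lambda_{z_{k-1}}$;
\item for each vertex $y$, with probability $P_0(z_{k-1},y)$ we put $z_k=y$ and $a_k=1$.
\end{itemize}
Independently, take $f$ of law $\nu$ and strings $\xi^1,\xi^2,\eta^1,\eta^2,\eta^3\in\{0,1\}^n$ of independent fair bits. For $0\leq k\leq n$ define
\[
\gamma^{ij}_k=\Big(\prod_{l\leq k}a_l^{\eta^j_l}\Big)\Big(\prod_{l>k}a_l^{\xi^i_l}\Big)z_k,
\qquad
w^{ij}_k=\Big(\prod_{l\leq k}a_l^{\eta^j_l-\xi^i_l}\Big)z_k .
\]
Since $A$ is abelian and $P=P_0+\varepsilon Q$ is $A$-invariant, each $w^{ij}$ is a random walk with kernel $P$. This holds with respect to the filtration generated by $f$ and by the skeleton and the bits up to time $k$. Moreover $\gamma^{ij}=b_iw^{ij}$, where $b_i=\prod_{l\leq n}a_l^{\xi^i_l}\in A$.

The first vertex of $\gamma^{ij}$ does not depend on $j$, and its last vertex does not depend on $i$. So the paths $\gamma^{11},\gamma^{12},\gamma^{21},\gamma^{22}$ form a quadrilateral. Also, as $\nu$ is $A$-invariant, $f\circ b_1$ has law $\nu$ and is independent of the skeleton and the bits. Hence statements about $f$ along $(\gamma^{11},\gamma^{12})$, including efficiency, have the same probability as the corresponding statements for $(w^{11},w^{12})$.

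Put $I_{ij}=\min_kf(\gamma^{ij}_k)$. Differences of these numbers are well defined, although $f$ is only defined modulo constants.

\smallskip
\emph{Step 3: two of the minima are often close.} For $n\geq n_0$, each side of the quadrilateral is $\delta$-efficient for $f$ with probability at least $\delta$. Given $f$ and the skeleton, the indicator of this event for $\gamma^{ij}$ has the form $\Theta(\xi^i,\eta^j)$. Two applications of the Cauchy--Schwarz inequality, followed by Jensen's inequality, give
\[
\E\prod_{i,j\in\{1,2\}}\Theta(\xi^i,\eta^j)\geq\delta^4 .
\]
Suppose all four sides are $\delta$-efficient. The endpoints of the heaviest side are joined by the other three, so one of those has at least $\delta/3$ times its weight. Now $e^{-I_{ij}}\leq\ell_f(\gamma^{ij})\leq(n+1)e^{-I_{ij}}$. We conclude that, with probability at least $\delta^4$,
\begin{equation}\label{eq-close}
\text{two of }I_{11},I_{12},I_{21},I_{22}\text{ differ by at most }\log(3(n+1)/\delta).
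\end{equation}

\smallskip
\emph{Step 4: sides with a common starting point.} We show that for every sequence $r_n=o(\sqrt n)$,
\begin{equation}\label{eq-far}
\Prob(|I_{11}-I_{12}|\leq r_n)\longrightarrow0 .
\end{equation}
By Step 2 we may work with $w=w^{11}$ and $w'=w^{12}$. The processes $M_k=f(w_k)-f(z_0)$ and $M'_k=f(w'_k)-f(z_0)$ are martingales with bounded increments in the same filtration. Their $k$-th increments have conditional variances $u(f,w_{k-1})$ and $u(f,w'_{k-1})$, where
\[
u(f,y)=\sum_{y'}P(y,y')(f(y')-f(y))^2 .
\]
With conditional probability $\varepsilon/2$, step $k$ is a switch and $\xi^1_k=0$. In that case, once $a_k$ and $\eta^2_k$ are known, the increment of $M'$ is determined. The increment of $M$ is then $0$ or $f(a_kw_{k-1})-f(w_{k-1})$ with equal probability. Since $\lambda_{z_{k-1}}=\lambda_{w_{k-1}}$, the $k$-th increment of $M-M'$ has conditional variance at least $v(f,w_{k-1})$, where
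\[
v(f,y)=\frac\varepsilon8\int(f(ay)-f(y))^2\,d\lambda_y(a).
\]
The functions $u,v$ are $L$-invariant, and $\bar u,\bar v>0$ by the choice of $\nu$.

Rescale $(M,M')$ by $n$ in time and $\sqrt{\bar un}$ in space, and interpolate linearly. By Burkholder's inequality, increments over $k$ steps have fourth moments $O(k^2)$. So the rescaled processes are tight in $C([0,1],\R^2)$, and their squares are uniformly integrable. Let $(X,X')$ be a subsequential limit, with its natural filtration, and put $\kappa=\bar v/\bar u$. By \eqref{eq-ergodic}, the processes $X_t$, $X'_t$, $X_t^2-t$ and $X_t'^2-t$ are martingales, and $(X_t-X'_t)^2-\kappa t$ is a submartingale.

By L\'evy's characterization, $X$ and $X'$ are Brownian motions in this filtration. The process $\langle X-X'\rangle_t-\kappa t$ is non-decreasing, so $d\langle X,X'\rangle_t\leq(1-\kappa/2)\,dt$. Lemma \ref{lem-Brownian} gives $\min X\neq\min X'$ almost surely. This holds for every subsequential limit, and the minimum is a continuous functional, so \eqref{eq-far} follows.

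\smallskip
\emph{Step 5: the other pairs of sides.} Write $\Prob_x$ for the law of the construction started from $z_0=x$, and put
\begin{align*}
\Phi(x,y)&=\Prob_x(z_n=y,\ |I_{11}-I_{12}|\leq r_n),\\
\Phi'(x,y)&=\Prob_x(z_n=y,\ |I_{11}-I_{21}|\leq r_n).
\end{align*}
These functions are $L$-invariant. Reversing a skeleton preserves its probability given its starting point, since $P_0$ is symmetric. If we also reverse the bit strings and exchange $\xi^i$ with $\eta^i$ for $i=1,2$, then $\gamma^{ij}$ becomes the reverse of $\gamma^{ji}$. Hence $\Phi'(x,y)=\Phi(y,x)$, and \eqref{eq-MTP} gives
\[
\Prob(|I_{11}-I_{21}|\leq r_n)=\Prob(|I_{11}-I_{12}|\leq r_n)\longrightarrow0 .
\]

For opposite sides, condition on everything except $\eta^2$ and $\eta^3$. Then $I_{11}$ is determined, while $I_{22}$ and $I_{23}$ are independent and identically distributed. By Jensen's inequality,
\[
\Prob(|I_{11}-I_{22}|\leq r_n)^2\leq\Prob(|I_{22}-I_{23}|\leq2r_n)=\Prob(|I_{11}-I_{12}|\leq2r_n)\longrightarrow0 .
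\]
By symmetry this covers all six pairs of sides. So the probability of \eqref{eq-close} tends to zero, contradicting Step 3. This proves Theorem \ref{thm-invariance}. \qed

\section{Envelopes of solvable groups}\label{sec-solvable}

\subsection{Normal closures of abelian subgroups}\label{subsec-closures}

\begin{Proposition}\label{prop-abelian}
Let $O$ be an amenable tdlc group with a solvable cocompact subgroup. Suppose that $O$ is generated by a compact open subgroup $U$ and a finite set $F$, and that each $a\in F$ lies in a closed abelian subgroup $N_a$ with cocompact normalizer. Then $O$ has polynomial growth.
\end{Proposition}

\begin{proof}
By Lemma \ref{lem-modular} the modular function of $O$ is trivial on $F$, so $O$ is unimodular. Suppose that $O$ does not have polynomial growth. Then neither does its solvable cocompact subgroup. By Proposition \ref{prop-existence}, some cocompact subgroup of $O$ has a branching character. Lemma \ref{lem-height} gives a harmonic height $h$ on a Cayley--Abels graph $O/U$ in which $gU$ is adjacent to $gaU$ for all $g\in O$ and $a\in F$.

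Theorem \ref{thm-invariance}, applied to the subgroup $gN_ag^{-1}$ and the vertex $gU$, gives $h(gaU)=h(gU)$. So the function $g\mapsto h(gU)$ is right-invariant under $U$ and $F$, and is therefore constant. A harmonic height is never constant, so this is a contradiction.
\end{proof}

We will apply this in the following situation. Let $\Gamma$ be a cocompact subgroup of a tdlc group $G$, let $N$ be a closed normal subgroup of $\Gamma$, and fix a compact open subgroup $U$ of $G$. For a finite subset $F$ of $\bigcup_{g\in G}gNg^{-1}$, put $O_F=\langle U,F\rangle$. We record two observations.
\begin{itemize}
\item[(a)] Each $a\in F$ lies in a subgroup $N_a=gNg^{-1}\cap O_F$, and $N_a$ is normalized by the cocompact subgroup $g\Gamma g^{-1}\cap O_F$ of $O_F$.
\item[(b)] If every $O_F$ has polynomial growth, then the smallest closed normal subgroup of $G$ containing $N$ is regionally polynomial. Indeed it lies in the directed union of the $O_F$, which is open and regionally polynomial.
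\end{itemize}

\begin{Corollary}\label{cor-some-series}
An amenable tdlc group $G$ with a solvable cocompact subgroup $\Gamma$ has a polynomial series.
\end{Corollary}

\begin{proof}
We use induction on the derived length of $\Gamma$. If $\Gamma$ is abelian, then $G$ is regionally polynomial. Otherwise let $N$ be the closure of the last non-trivial derived subgroup of $\Gamma$. By (a), Proposition \ref{prop-abelian} and (b), $N$ lies in a regionally polynomial closed normal subgroup $R$ of $G$. The closure of the image of $\Gamma$ in $G/R$ is cocompact and has smaller derived length.
\end{proof}

\subsection{The proofs of Theorems \ref{thm-series} and \ref{thm-nilp}}

\begin{Proposition}\label{prop-nilpotent}
Proposition \ref{prop-abelian} remains true when the subgroups $N_a$ are only assumed to be nilpotent.
\end{Proposition}

\begin{proof}
Suppose that $O$ does not have polynomial growth. By Corollary \ref{cor-some-series}, Proposition \ref{prop-existence} now applies to $O$ itself. So a finite index open normal subgroup $O'$ has a branching character. Let $M$ be the common kernel of its finitely many $O$-conjugates. Then $M$ is open and normal in $O$, and $O/M$ is infinite.

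Let $L_a$ be the normalizer of $N_a$. Each of these conjugates restricts to a branching character of $L_a\cap O'$, so $N_a\cap O'\leq M$ by Lemma \ref{lem-nilp-kernel}. Thus the image of $N_a$ in $O/M$ is finite, and its normalizer has finite index. Every element of $F$ therefore has finite order and finitely many conjugates in $O/M$. By Dietzmann's lemma, the image of $F$ lies in a finite normal subgroup. As $U$ has finite image, $O/M$ is finite, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-series}]
Let $\Gamma$ be the solvable cocompact subgroup. If $d=1$, then $G$ is regionally polynomial. Otherwise choose a closed nilpotent normal subgroup $N$ of $\Gamma$ such that $\Gamma/N$ has nilpotent length at most $d-1$. By (a), Proposition \ref{prop-nilpotent} and (b), $N$ lies in a regionally polynomial closed normal subgroup $R_1$ of $G$. The closure of the image of $\Gamma$ in $G/R_1$ is cocompact and has nilpotent length at most $d-1$. We conclude by induction.
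\end{proof}

For Theorem \ref{thm-nilp} we use a result of Bader--Duchesne--L\'ecureux \cite{BDL}: in a second countable locally compact group, an amenable invariant random subgroup is almost surely contained in the amenable radical. In particular, the radical contains every closed amenable subgroup that is normalized by a lattice.

\begin{proof}[Proof of Theorem \ref{thm-nilp}]
Let $N$ be a nilpotent normal subgroup of $\Gamma$, and let $O_F$ be as in \S\ref{subsec-closures}. The quotient of $O_F$ by the normal core of $U$ is second countable. By (a) and the result just quoted, $F$ lies in the amenable radical of $O_F$. That radical is then cocompact, so $O_F$ is amenable. The cocompact lattice $\Gamma\cap O_F$ is finitely generated and amenable, hence virtually solvable. So $O_F$ has polynomial growth by Proposition \ref{prop-nilpotent}, and (b) gives the conclusion. Linear groups satisfy the hypothesis by the Tits alternative.
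\end{proof}

\subsection{The proof of Theorem \ref{thm-EA}}

Let $\mathcal P_0$ consist of the trivial group. Let $\mathcal P_{i+1}$ be the class of groups in which every finitely generated subgroup has a normal subgroup in $\mathcal P_i$ with virtually polycyclic quotient. So $\mathcal P_1$ is the class of locally virtually polycyclic groups. All groups in these classes are elementary amenable, and Theorem \ref{thm-EA} follows from the next statement.

\begin{Theorem}\label{thm-depth}
Let $G$ be a cocompact envelope of a solvable group $\Gamma$ of nilpotent length at most $d$, where $d\geq1$. Then every discrete subgroup of $G$ belongs to $\mathcal P_d$.
\end{Theorem}

\begin{proof}
The group $G$ is amenable, since it has an amenable lattice. Theorem \ref{thm-series}, applied to $Q=G/G^0$ and the closure of the image of $\Gamma$, gives a polynomial series $1=R_0\leq\dots\leq R_d=Q$. We prove by induction on $i\geq1$ that
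\begin{itemize}
\item[$(*)_i$] a discrete subgroup of $G$ with relatively compact image in $Q/R_i$ belongs to $\mathcal P_i$.
\end{itemize}
The theorem is the case $i=d$.

Let $\Lambda_0$ be a finitely generated subgroup of such a group, and let $K$ be a compact subgroup of $Q/R_i$ containing its image. The preimage of $K$ in $Q/R_{i-1}$ contains $R_i/R_{i-1}$ as a cocompact subgroup, so it is regionally polynomial. The image of $\Lambda_0$ in $Q/R_{i-1}$ therefore lies in a closed subgroup of polynomial growth. Hence $\Lambda_0$ has a normal subgroup $\Lambda_1$ with relatively compact image in $Q/R_{i-1}$, such that $\Lambda_0/\Lambda_1$ is virtually nilpotent.

If $i\geq2$, then $\Lambda_1\in\mathcal P_{i-1}$ by induction, as required. If $i=1$, then $\Lambda_1$ is a discrete subgroup of an amenable connected-by-compact group. Modulo a compact normal subgroup, such a group is a virtually connected amenable Lie group, so its discrete subgroups are virtually polycyclic (see \cite[\S 1.2 and \S 3.1]{LB}). Thus $\Lambda_0$ is virtually polycyclic.
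\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-linear}]
We may replace $\Gamma$ by a nilpotent-by-abelian subgroup of finite index. Let $G$ be the common envelope, and keep the notation above. By the proof of Theorem \ref{thm-series}, we can choose $R_1$ so that $\Gamma$ has abelian image in $Q/R_1$. This quotient is compactly generated, so it has a compact open normal subgroup $K$ with virtually abelian quotient. The elements of $\Lambda$ mapping into $K$ form a normal subgroup, which is locally virtually polycyclic by $(*)_1$. If $G$ is totally disconnected, the group $\Lambda_1$ in the proof of $(*)_1$ is finite, so this normal subgroup is locally virtually nilpotent.
\end{proof}

When $\Gamma$ is finitely generated of finite rank, $\Lambda$ is virtually solvable as soon as it has no infinite locally finite normal subgroup \cite[Theorem 2]{LB}. Erschler's construction shows that this refinement does not extend to infinite rank.

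\begin{Example}
Let $B=\Z^5\rtimes\mathrm{Alt}(5)$, for the permutation action, and $B'=\Z^5\times\Z/60\Z$. In each group, take as generators the products of an element of the finite factor with a vector in $\{0,\pm e_1,\dots,\pm e_5\}$. The two Cayley graphs are isomorphic. As in \cite{Erschler}, the metabelian group $\Gamma=B'\wr\Z$ and the group $\Lambda=B\wr\Z$ then have a common Cayley graph. The group $\Lambda$ is not virtually solvable, and it has no non-trivial locally finite normal subgroup. It is (locally virtually abelian)-by-$\Z$, in accordance with Corollary \ref{cor-linear}.
\end{Example}

\end{document}
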